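\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\title{The simplex is a stable maximizer of the isotropic constant, but not the only local maximizer}
\author{Claude}
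\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rademacher proved that a simplicial polytope maximizing the isotropic constant $L_K$, even locally, is a simplex. A recent theorem of OpenAI removes the hypothesis on the body for global maximizers. We study what remains true for near maximizers and for local maximizers.

For near maximizers we prove a stability estimate of optimal order: in each dimension, the gap between $L_K$ and its maximum is comparable to the symmetric difference distance from $K$ to the simplices. For local maximizers we show that the hypothesis cannot be removed: in every dimension $d\geq5$ there is a local maximizer, strict up to affine maps, that is not a polytope. For $d=5$ it is the set of positive semidefinite $3\times3$ matrices of trace one.
\end{abstract}

\section{Introduction}

For a convex body $K\subseteq\RR^d$, write $A(K)$ for the covariance matrix of a uniformly random point of $K$. The \emph{isotropic constant} is the affine invariant given by $L_K^{2d}=\det A(K)/\vol(K)^2$. Klartag and Lehec \cite{KL} solved Bourgain's slicing problem by bounding it by a universal constant.

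The finer problem of identifying the maximizers was long approached by perturbation. The results obtained in this way apply to \emph{local maximizers}, meaning local maxima of $K\mapsto L_K$ in the Hausdorff topology:
\begin{itemize}
\item A local maximizer has no boundary point of positive generalized Gauss curvature (Meyer and Reisner \cite{MR}, extending Campi, Colesanti and Gronchi \cite{CCG}).
\item A local maximizer that is a simplicial polytope is a simplex (Rademacher \cite{R}). It is enough that the polytope have one vertex all of whose facets are simplices (Kipp \cite{Kipp1}).
\item The polar of a local maximizer has few Minkowski summands (Kipp \cite{Kipp2}).
\end{itemize}
In October 2026, a preprint of OpenAI \cite{OAI} showed by a different method that the \emph{global} maximizers are exactly the simplices (Theorem \ref{thm:oai} below). Two natural questions are left. How close to a simplex must a near maximizer be? Is every local maximizer a simplex?

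Let $S_d$ be a $d$-dimensional simplex. For convex bodies $K,M$ let
\[
\dist(K,M)=\inf_\varphi\frac{\vol(K\,\triangle\,\varphi M)}{\vol(\varphi M)}\in[0,1],
\]
where $\varphi$ ranges over invertible affine maps. This vanishes only if $K$ is an affine image of $M$. Our first result answers the first question.

\begin{theorem}\label{thm:stable}
For every $d\geq2$ there are $c_d,C_d>0$ such that every convex body $K\subseteq\RR^d$ satisfies
\[
c_d\dist(K,S_d)\leq L_{S_d}-L_K\leq C_d\dist(K,S_d).
\]
\end{theorem}

The left inequality strengthens the main theorems of \cite{R} and \cite{OAI}, and the right one shows that its order is optimal. We use \cite{OAI} only to reduce to bodies close to $S_d$. In the plane, a stability estimate for the Banach--Mazur distance is due to Ambrus and B\"or\"oczky \cite{AB}. The proof in \cite{OAI} has a remainder term, expressed through a transport map, which is used there to settle the case of equality.

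Our second and main result answers the second question in the negative. Let $\Sym_m$ be the space of real symmetric $m\times m$ matrices. For $d\geq5$ let
\[
P_d=\Bigl\{(Y,x)\in\Sym_3\times\RR^{d-5} : Y\succeq0,\ x\geq0,\ \tr Y+\sum_ix_i=1\Bigr\}.
\]
This is a $d$-dimensional convex body and not a polytope. For $d>5$ it is an iterated pyramid over $P_5$.

\begin{theorem}\label{thm:local}
Let $d\geq5$. There is $c>0$ such that every convex body $K$ in some Hausdorff neighborhood of $P_d$ satisfies
\[
L_{P_d}-L_K\geq c\dist(K,P_d)^2 .
\]
In particular, $P_d$ is a local maximizer of the isotropic constant.
\end{theorem}

The proof does not use \cite{OAI}, and the competitors $K$ are arbitrary convex bodies. To our knowledge no local maximizer other than the simplex was known. Non-simplices also appear among polytopes once the number of vertices is bounded.

\begin{corollary}\label{cor:polytopes}
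For $d\geq5$ and all large $M$, some polytope other than a simplex is a local maximizer of the isotropic constant among $d$-dimensional polytopes with at most $M$ vertices.
\end{corollary}

Mahler's problem offers a comparison. Kim and Reisner \cite{KR} proved linear local stability of the volume product at the simplex, which is the analogue of the local part of Theorem \ref{thm:stable}. Chen, Li, Xi and Xu \cite{CLXX} settled the three-dimensional Mahler conjecture by local deformations of polytopes with a bounded number of vertices. Theorem \ref{thm:local} and Corollary \ref{cor:polytopes} show that for the isotropic constant and $d\geq5$, local optimality does not single out the simplex.

Our constants come from compactness arguments and are not explicit. We do not know whether there are local maximizers other than simplices for $d=3,4$, or whether such a body can be a polytope.

Sections \ref{sec:prelim} and \ref{sec:derivative} treat $S_d$ and $P_d$ together. Sections \ref{sec:stable} and \ref{sec:local} contain the proofs of the two theorems.

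\section{Preliminaries}\label{sec:prelim}

\begin{theorem}[{\cite[Theorem 1.1]{OAI}}]\label{thm:oai}
Every convex body $K\subseteq\RR^d$ satisfies $L_K\leq L_{S_d}$, with equality if and only if $K$ is a simplex.
\end{theorem}

\paragraph{Cones.}
Following Klartag \cite{Klartag}, we replace bodies by exponential measures on cones in dimension $N=d+1$. Our reference cone $\Omega$ is either
\[
\RR_+^N\qquad\text{or}\qquad\{(Y,x)\in\Sym_3\times\RR^{d-5}: Y\succeq0,\ x\geq0\}.
\]
Points are written $z=(Y,x)$. For the first cone, all terms and faces involving $Y$ are to be omitted. Let $T(z)=\tr Y+\sum_ix_i$. Then $K_0=\Omega\cap\{T=1\}$ is $S_d$ or $P_d$.

A convex body $K\subseteq\{T=1\}$ generates a cone $\Omega_K$. Let $V_K=\int_{\Omega_K}e^{-T}$ and let $\mu_K$ have density $e^{-T}/V_K$ on $\Omega_K$. A sample from $\mu_K$ is a uniform point of $K$ multiplied by an independent Gamma$(N)$ variable. It follows that
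\[
J(K):=\log\det\Cov(\mu_K)-2\log V_K=\log L_K^{2d}+\text{a constant depending only on $\Omega$}.
\]

The Wishart law $\mathcal W(m,p)$ has density proportional to $(\det Y)^{p-(m+1)/2}e^{-\tr Y}$ on positive definite matrices, and Laplace transform $\det(I+\Theta)^{-p}$ \cite[Chapter 3]{Muirhead}. If it is tilted by $e^{-\tr\Theta Y}$ and $\Sigma=(I+\Theta)^{-1}$, then $\E Y=p\Sigma$ and, for symmetric $A,B$,
\begin{equation}\label{equ:wishart}
\begin{aligned}
\Cov(\tr AY,\tr BY)&=p\tr(A\Sigma B\Sigma),\\
\E\tr(AYBY)&=p(p+\tfrac12)\tr(A\Sigma B\Sigma)+\tfrac p2\tr(A\Sigma)\tr(B\Sigma).
\end{aligned}
\end{equation}
Under $\mu_{K_0}$, the matrix $Y$ has law $\mathcal W(3,2)$ and the $x_i$ are independent exponentials of rate 1. So $\mu_{K_0}$ has mean $\bar z=(2I,\ones)$, and has identity covariance for the norm $|z|_*^2=\frac12\tr Y^2+|x|^2$. Let
\[
q(z)=|z-\bar z|_*^2-N-2=\tfrac12\tr Y^2+|x|^2-2T(z)-2 .
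\]
This is the counterpart for cones of the function $\norm{X}^2-d-2$ in the first order condition of \cite{R}.

\paragraph{Faces.}
By a \emph{face} we mean one of the following sets, which cover $\partial\Omega$. Each carries a probability measure.
\begin{itemize}
\item $F_v=\{z\in\Omega: Yv=0\}$, for $v$ in the unit sphere $\mathbb S^2$. Here $Y$ is viewed as an operator on $v^\perp$ and has law $\mathcal W(2,5/2)$.
\item $F_i=\{z\in\Omega: x_i=0\}$. Here $Y$ has law $\mathcal W(3,2)$.
\end{itemize}
In both cases the remaining coordinates of $x$ are independent exponentials of rate 1. We write $\E_F$ for the expectation on $F$, and $\E_0$ for the average of $\E_{F_v}$ over $v\in\mathbb S^2$. On every face, $T$ has law Gamma$(d)$ and is independent of $z/T$. So a weight such as $(1+T)^2e^{T/2}$ changes the integral of a non-negative homogeneous function only by a constant factor. We use this without further mention.

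Let $e=(I,\delta\ones)$ and $\kappa=T(e)$, where $\delta\in(0,1]$ will be fixed in Section \ref{sec:local}. For the simplex take $\delta=1$. Unless stated otherwise, constants $c,C>0$ may depend on $d$ and $\delta$. Every point of $\RR^N$ is uniquely $b+te$ with $b\in\partial\Omega$ and $t\in\RR$. Define a measure $\sigma$ on $\partial\Omega$ by $\int f\ud\sigma=3\E_0f+\delta\sum_i\E_{F_i}f$. Then
\begin{equation}\label{equ:fubini}
\frac1{V_{K_0}}\int_{\RR^N}fe^{-T}=\int_{\partial\Omega}\int_\RR f(b+te)e^{-\kappa t}\ud t\ud\sigma(b).
\end{equation}
Indeed, under $\mu_{K_0}$ we have $t=\min(\lambda_{\min}(Y),\min_ix_i/\delta)$. The eigenvalues of $Y$ have density proportional to $e^{-\sum\lambda_a}\prod_{a<b}|\lambda_a-\lambda_b|$. Hence $\lambda_{\min}(Y)$ is exponential of rate 3 and independent of $Y-\lambda_{\min}(Y)I$, which has law $\mathcal W(2,5/2)$ on a uniformly random plane. Lack of memory gives \eqref{equ:fubini} on $\Omega$, and translation along $e$ gives it everywhere.

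For $K$ close to $K_0$, let
\[
G_K(z)=\min\{t: z+te\in\Omega_K\},\qquad W=W_K=G_K|_{\partial\Omega},\qquad\eta=\sup_{\partial\Omega\setminus\{0\}}|W|/T .
\]
The function $G_K$ is convex, positively homogeneous and $C$-Lipschitz, and $G_K(z+te)=G_K(z)-t$. We have $\eta\to0$ as $K\to K_0$. Norms of $W$ are taken in $L^p(\sigma)$. By \eqref{equ:fubini}, $\vol(K\triangle K_0)\leq C\norm W_1$.

\section{Derivatives with respect to moving the boundary}\label{sec:derivative}

We first expand $J$ to second order. No regularity of $K$ is needed, because no derivative of $W$ appears.

\begin{lemma}[expansion]\label{lem:expansion}
For $K$ close to $K_0$ we have $J(K)-J(K_0)\leq(V_{K_0}/V_K)\,\mathcal I(K)$, where
\[
\mathcal I(K)=-\int qW\ud\sigma+\frac12\int(\kappa q-\partial_eq)W^2\ud\sigma+O(\eta\norm W_2^2).
\]
\end{lemma}
\begin{proof}
Define $\mathcal I(K)=V_{K_0}^{-1}\bigl(\int_{\Omega_K}-\int_\Omega\bigr)qe^{-T}$. By \eqref{equ:fubini},
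\[
\mathcal I(K)=-\int\int_0^{W(b)}q(b+te)e^{-\kappa t}\ud t\ud\sigma(b),
\]
and Taylor's formula in $t$ gives the stated expansion. Let $r=V_K/V_{K_0}$. As $\int q\ud\mu_{K_0}=-2$, we have $\int q\ud\mu_K=(\mathcal I(K)-2)/r$. Apply $\log\det M\leq\tr M-N$ to the covariance of $\mu_K$ in the norm $|\cdot|_*$ to get
\[
J(K)-J(K_0)\leq\int(q+2)\ud\mu_K-2\log r=\frac{\mathcal I(K)}r+2\Bigl(1-\frac1r-\log r\Bigr)\leq\frac{\mathcal I(K)}r.\qedhere
\]
\end{proof}

For polytopes, Kipp \cite{Kipp1,Kipp2} showed that local maximality forces the first order term to have a sign on convex functions on each facet. We verify this condition for our cones, in a quantitative form. Fix a face $F$ and let $m\in\{2,3\}$ be the size of its matrices. Let $(E_r)$ be an orthonormal basis of $\Sym_m$ and let $Z_r=Y^{1/2}E_rY^{1/2}$. Then
\begin{equation}\label{equ:basis}
\sum_r\tr(AZ_r)Z_r=YAY,\qquad\sum_rZ_rY^{-1}Z_r=\frac{m+1}2\,Y .
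\end{equation}
On $F$ define
\[
\cL f=\frac12\sum_rD^2_Yf[Z_r,Z_r]+\sum_ix_i^2\partial_{x_i}^2f,\qquad Q=q-2(T-N).
\]
The operator $\cL$ has polynomial coefficients and is elliptic in $\relint F$. A \emph{cutoff} is a smooth function $\chi:\relint F\to[0,1]$ with compact support. Integrating by parts twice gives a smooth compactly supported $q_\chi$ with $\E_F(q_\chi f)=\E_F(\chi\cL f)$ for all smooth $f$.

\begin{lemma}[first order term]\label{lem:first}
Let $F$ be a face.
\begin{enumerate}
\item If $f$ is smooth with derivatives of polynomial growth, then $\E_F(Qf)=\E_F\cL f$. If $f$ is homogeneous of degree $k$, then $\E_F(qf)=\E_F(Qf)+2(k-1)\E_Ff$.
\item If $f$ is convex and Lipschitz on the span of $F$, then $\E_F(Qf)\geq\E_F(q_\chi f)\geq0$ for every cutoff $\chi$. In particular, $D(F):=\E_F(qW)\geq0$.
\item Let $\ell_F$ be the orthogonal projection of $W$ onto the linear functions in $L^2(F,\E_F)$. Then $\E_F|W-\ell_F|\leq CD(F)$, and $|W-\ell_F|\leq C_\Gamma D(F)$ on each compact $\Gamma\subseteq\relint F$.
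\end{enumerate}
\end{lemma}
\begin{proof}
1. By uniqueness of Laplace transforms, it is enough to check the first identity for $f=e^{-\tr\Theta Y-\theta\cdot x}$. In this case $\cL f=\bigl(\frac12\tr(\Theta Y\Theta Y)+\sum\theta_i^2x_i^2\bigr)f$. Tilt the measure by $f$. Every face has $p+\frac{m+1}2=4$, so \eqref{equ:wishart} and $\Theta\Sigma=I-\Sigma$ give
\[
\E\tr(\Theta Y\Theta Y)=\E\tr Y^2-8\E\tr Y+4pm .
\]
For each free coordinate, $\E\theta_i^2x_i^2=\E(x_i^2-4x_i+2)$. Adding these gives the mean of $\frac12\tr Y^2+|x|^2-4T+2d=Q$, as required. The second identity follows from $\E_F(Tf)=(d+k)\E_Ff$.

2. For smooth convex $f$ we have $\cL f\geq0$, so part 1 applies. The general case follows by mollification.

3. Let $e_F\in\relint F$ have $Y=I$ and all free $x_i$ equal to 1. Subtract from $G_K$ a supporting linear function at $e_F$. This gives a convex homogeneous $\psi\geq0$ with $\psi(e_F)=0$ and $\E_F(Q\psi)=D(F)$. We claim that all such $\psi$ satisfy
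\begin{equation}\label{equ:coercive}
\E_F\psi\leq C\E_F(Q\psi).
\end{equation}
This suffices, because both $\sup_\Gamma\psi$ (by convexity) and the coefficients of the projection of $\psi$ are $O(\E_F\psi)$.

For a mollification of $\psi$, which is still convex and non-negative, we have
\[
\psi(z)\leq2\psi(z+e_F)+\int_0^2s\,\partial_{e_F}^2\psi(z+se_F)\ud s .
\]
Integrate over $F\cap\{T\leq1\}$ and substitute $u=z+se_F$. The density of $\E_F$ at $z$ is at most $C$ times its density at $u$. The variable $s$ is at most $s(u)=\max\{s:u-se_F\in F\}$. Also $s(u)^2\partial_{e_F}^2\psi(u)\leq C\cL\psi(u)$, since $\tr(AYAY)\geq s^2\tr A^2$ whenever $Y\succeq sI$. Using part 1 and removing the mollification, we get
\begin{equation}\label{equ:hardy}
\E_F\psi\leq C\sup_{\Gamma_0}\psi+C\E_F(Q\psi),\qquad\Gamma_0=e_F+(F\cap\{T\leq1\}).
\end{equation}
If \eqref{equ:coercive} fails, there are $\psi_k$ with $\E_F\psi_k=1$ and $\E_F(Q\psi_k)\to0$. A subsequence converges locally uniformly in $\relint F$ to a convex $\psi_\infty\geq0$ that vanishes at $e_F$. By part 2, $\E_F(q_\chi\psi_\infty)=0$ for every cutoff. So $\psi_\infty$ is affine, hence zero. This contradicts \eqref{equ:hardy}.
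\end{proof}

Finally we account for affine invariance. Let $\mathcal Z\subseteq L^2(\sigma)$ consist of the functions that are linear on each $F_i$ and have the form $z\mapsto v^T\Phi(z)v$ on the $F_v$, for a linear map $\Phi:\RR^N\to\Sym_3$ not depending on $v$.

\begin{lemma}[normalization]\label{lem:normalize}
Let $\pi$ be a bounded linear map from $L^2(\sigma)$ to a finite-dimensional space, and assume that $\pi|_{\mathcal Z}$ is onto. If $K_k\to K_0$, then for large $k$ there are affine images $K_k'$ of $K_k$ such that $K_k'\to K_0$ and $\pi W_{K_k'}=0$.
\end{lemma}
\begin{proof}
For a linear map $a$ of $\RR^N$, define $w_a(z)$ to be $v^TY(az)v$ on $F_v$ and $x_i(az)/\delta$ on $F_i$. These functions make up $\mathcal Z$. The maps $a(Y,x)=(SY+YS,(s_ix_i)_i)$, with $S\in\Sym_3$, have $w_a=0$, and for them $T\circ a$ is an arbitrary linear functional. So $\mathcal Z=\{w_a: T\circ a=0\}$. Choose a subspace $\mathcal A\subseteq\{a:T\circ a=0\}$ on which $a\mapsto\pi w_a$ is bijective.

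For small $a\in\mathcal A$, the map $I+a$ acts affinely on $\{T=1\}$. We have $W_{(I+a)K_0}=w_a+o(|a|)$ at every smooth point of $\partial\Omega$, and hence in $L^2(\sigma)$ by dominated convergence. On a small ball, the continuous maps $a\mapsto\pi W_{(I+a)K_k}$ converge uniformly to $\pi W_{(I+a)K_0}=\pi w_a+o(|a|)$. By Brouwer's theorem they have a zero in the ball for large $k$. Let the radius tend slowly to zero.
\end{proof}

\section{Proof of Theorem \ref{thm:stable}}\label{sec:stable}

\emph{Proof idea:} An affine map can move the facets of a simplex independently. After this freedom is used, every remaining perturbation loses at first order.

\begin{proof}
Suppose that $L_{S_d}-L_{K_k}<\dist(K_k,S_d)/k$ for some bodies $K_k$. By John's theorem, Blaschke selection and Theorem \ref{thm:oai}, we may pass to a subsequence and to affine images so that $K_k\to K_0=S_d$. By Lemma \ref{lem:normalize} we may also assume that $\ell_{F_i}=0$ for all $i$. Then Lemma \ref{lem:first} gives $\int qW\ud\sigma\geq c\norm W_1$. The other terms in $\mathcal I(K_k)$ are $O(\norm W_2^2)=O(\eta\norm W_1)$. So Lemma \ref{lem:expansion} gives, for large $k$,
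\[
J(K_k)-J(K_0)\leq-c\norm W_1\leq-c'\dist(K_k,S_d),
\]
a contradiction. This proves the left inequality.

For the right inequality we may assume that $\dist(K,S_d)$ is small and, after an affine map, that $\vol(K\triangle S_d)\leq C\dist(K,S_d)$ for a fixed simplex $S_d$. Convexity then confines $K$ to a fixed ball. So the integrals of monomials of degree at most two over $K$ and over $S_d$ differ by $O(\dist(K,S_d))$, and so do the isotropic constants.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

\emph{Proof idea:} By Lemma \ref{lem:first}, the only perturbations that do not lose at first order are linear on each face. Such a perturbation gains an amount $\cP$ at second order. However, the faces $F_v$ form a curved family, and convexity forces $W$ to bend inside them. The bending costs an amount $\cG$ that is quadratic in the derivative with respect to $v$. An expansion in spherical harmonics shows that $\cG>\cP$ once the affine maps are factored out.

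\medskip

Let $\cH$ be the space of functions on $\bigcup_vF_v$ that are square integrable for $\E_0$ and linear on each $F_v$. They have the form
\[
w(Y,x)=\tr(\Lambda(v)Y)+s(v)\cdot x,\qquad\Lambda=\alpha I+h,
\]
where $\alpha$ and the $s_i$ are even functions on $\mathbb S^2$ and $h$ is an even field of traceless symmetric operators on the tangent planes $v^\perp$. We write $\norm\cdot$ for $L^2$ norms with respect to the uniform probability on $\mathbb S^2$. The quantity $\E_0w^2$ is comparable to $\norm\alpha^2+\norm h^2+\norm s^2$.

We use the standard decomposition of these fields under $SO(3)$; see \cite{Sandberg}. In degree $n$, the functions $\alpha$ and $s_i$ are spherical harmonics, and they vanish if $n$ is odd. The field $h$ has degrees $n\geq2$. For $n$ even it is the traceless Hessian of a harmonic $f$ of degree $n$. For $n$ odd it is the symmetrized gradient of $v\times\nabla f$. In degree $n$,
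\begin{equation}\label{equ:harmonics}
\norm{\nabla\alpha}^2=n(n+1)\norm\alpha^2,\qquad
\norm{\dv h}^2=\frac{n(n+1)-2}2\norm h^2,\qquad
\norm{\nabla h}^2=2\norm{\dv h}^2-2\norm h^2 .
\end{equation}
Let $w_n$ be the part of $w$ of degree at most $n$. Call $w$ \emph{reduced} if $\alpha$ and $s$ have no component of degree at most 2 and $h$ has none of degree at most 4.

For smooth $w\in\cH$ and $z\in F_v$, let $g_w(z)\in v^\perp$ be the vector with components $\tr(\Lambda_aY)+\nabla_as\cdot x$. Here $a=1,2$ refers to an orthonormal basis of $v^\perp$ and $\Lambda_a=\nabla_a\Lambda$ is the covariant derivative. Define
\[
\cP(w)=\frac32\E_0\bigl((3q-\partial_{(I,0)}q)w^2\bigr),\qquad
\cG(w)=\frac34\E_0\cL\bigl(g_w^TY^{-1}g_w\bigr).
\]
The form $\cP$ is bounded on $\cH$. The integrand of $\cG$ is non-negative, because $g_w^TY^{-1}g_w$ is convex on each $\relint F_v$. Neither form depends on $\delta$.

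\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $c_0$ be the constant of Lemma \ref{lem:hessian} below. Fix $\delta$ so small that all $w\in\cH$ satisfy
\begin{equation}\label{equ:delta}
\frac32\E_0\bigl((\kappa q-\partial_eq)w^2\bigr)\leq\cP(w)+\frac{c_0}2\E_0w^2 .
\end{equation}
If the theorem fails, there are $K_k\to P_d$ with $L_{P_d}-L_{K_k}<\dist(K_k,P_d)^2/k$.

Let $\ell\in\cH$ be given by $\ell_{F_v}$ on $F_v$. Let $\pi W$ record all the $\ell_{F_i}$ and those components of $\ell$ that vanish for reduced functions. We check that $\pi|_{\mathcal Z}$ is onto. In $\mathcal Z$, the $\ell_{F_i}$ are arbitrary and the $s_i$ are arbitrary quadratic forms in $v$. Also $\Lambda(v)$ is the compression to $v^\perp$ of an arbitrary symmetric matrix of quadratic forms in $v$. Taking this matrix to be $|v|^2D^2f$, the symmetric part of $D(v\times\nabla f)$, or $D^2f$, for a harmonic polynomial $f$ of degree 2, 3 or 4 respectively, produces every $h$ of those degrees. Adding a quadratic form times the identity then adjusts the components of $\alpha$ of degree at most 2.

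By Lemma \ref{lem:normalize} we may therefore assume that $\ell$ is reduced and that all $\ell_{F_i}$ vanish. We drop the index $k$ and put $\eps=\norm W_2$, which is positive and tends to zero. As $\dist(K,P_d)\leq C\eps$, Lemma \ref{lem:expansion} gives
\begin{equation}\label{equ:contra}
\liminf\mathcal I(K)/\eps^2\geq0 .
\end{equation}
In particular $\int qW\ud\sigma\leq C\eps^2$. That is, the $D(F_i)$ and the average of $D(F_v)$ are $O(\eps^2)$. On each face $|W-\ell_F|\leq C\eta T$, so Lemma \ref{lem:first} gives
\[
\E_0(W-\ell)^2+\sum_i\E_{F_i}W^2\leq C\eta\eps^2 .
\]
By Lemma \ref{lem:compact}, a subsequence of $\ell/\eps$ converges in $\cH$ to some $w$. Then $w$ is reduced and $3\E_0w^2=1$. Moreover $W/\eps\to w$ in $L^2(\sigma)$, with $w$ extended by zero on the $F_i$.

Now combine Lemma \ref{lem:expansion}, the inequalities $D(F_i)\geq0$, \eqref{equ:delta}, and Lemmas \ref{lem:bending} and \ref{lem:hessian}. For every $n$,
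\[
\limsup\frac{\mathcal I(K)}{\eps^2}\leq\cP(w)+\frac{c_0}2\E_0w^2-\cG(w_n)
\leq\cP(w)-\cP(w_n)+\frac{c_0}2\E_0w^2-c_0\E_0w_n^2 .
\]
As $n\to\infty$ the right side tends to $-c_0/6$. This contradicts \eqref{equ:contra}.
\end{proof}

\begin{lemma}[compactness]\label{lem:compact}
Let $K\to P_d$ along a sequence, with $\eps=\norm W_2>0$ and $\E_0(qW)\leq C\eps^2$. Then the functions $\ell/\eps$ form a precompact subset of $\cH$.
\end{lemma}
\begin{proof}
Let $\Lambda,s$ be the coefficients of $\ell$. For $\gamma\in SO(3)$ with columns $u,u',v$, let $\phi(\gamma)$ be either $u^T\Lambda(v)u$ or one of the $s_i(v)$. Then $|\phi|\leq C\eta$ and $\norm\phi_{L^2}\leq C\eps$. It is enough to show that $\phi/\eps$ is precompact in $L^2(SO(3))$. Let $R_1(\theta)$ and $R_3(\theta)$ be the rotations about the first and third axes.

Fix $\gamma$ and let $u,u_\theta,v_\theta$ be the columns of $\gamma R_1(\theta)$. Abbreviate $\phi(\theta)=\phi(\gamma R_1(\theta))$ and $D(\theta)=D(F_{v_\theta})$. Put
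\[
z_\theta=(u_\theta u_\theta^T+2uu^T,\,2\cdot\ones),\qquad f(\theta)=W(z_\theta).
\]
Let $\zeta$ be $(uu^T,0)$ or the unit vector of the coordinate $x_i$, according to the choice of $\phi$. Up to rotation, $z_\theta$ and $z_\theta\pm\zeta$ are fixed points of $\relint F_{v_\theta}$. So Lemma \ref{lem:first} gives
\[
W(z_\theta\pm\zeta)=f(\theta)\pm\phi(\theta)+O(D(\theta)).
\]
The midpoint of $z_{\theta+t}\pm\zeta$ and $z_{\theta-t}\mp\zeta$ is $z_\theta+O(t^2)$. As $G_K$ is convex and Lipschitz,
\[
|\phi(\theta+t)-\phi(\theta-t)|\leq f(\theta+t)+f(\theta-t)-2f(\theta)+C\bigl(t^2+D(\theta+t)+D(\theta-t)\bigr).
\]
When we integrate over the circle, the terms with $f$ cancel. With $\bar D=\int_0^{2\pi}D(\theta)\ud\theta$ we get, for all $t$,
\[
\norm{\phi(\cdot+t)-\phi}_{L^1}\leq C(t^2+\bar D).
\]
If $\bar D=0$, then $\phi$ is constant on the circle. Otherwise let $\tilde\phi$ be the moving average of $\phi$ over intervals of length $\bar D^{1/2}$. Then $\norm{\tilde\phi'}_{L^1}\leq C\bar D^{1/2}$ and $\norm{\phi-\tilde\phi}_{L^1}\leq C\bar D$. Using $\norm\cdot_{L^2}^2\leq\norm\cdot_{L^\infty}\norm\cdot_{L^1}$, we obtain
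\[
\norm{\tilde\phi(\cdot+t)-\tilde\phi}_{L^2}^2\leq C|t|\bar D,\qquad\norm{\phi-\tilde\phi}_{L^2}^2\leq C\eta\bar D .
\]
Averaging over $\gamma$ gives
\[
\norm{\phi(\cdot\,R_1(t))-\phi}_{L^2(SO(3))}^2\leq C(|t|+\eta)\eps^2 .
\]

On the other hand, $t\mapsto\phi(\gamma R_3(t))$ is a trigonometric polynomial of degree at most 2. Hence $\norm{\phi(\cdot\,R_3(t))-\phi}_{L^2}\leq C|t|\eps$. For small $a>0$, the products
\[
R=R_1(t_1)\cdot R_3(a)R_1(t_2)R_3(-a)\cdot R_3(t_3),\qquad|t_1|,|t_2|,|t_3|<a,
\]
fill a neighborhood of the identity, because the three axes involved are linearly independent. For all these $R$ we have $\norm{\phi(\cdot\,R)-\phi}_{L^2}\leq C(\sqrt a+\sqrt\eta)\eps$. Since $\eta\to0$, the Kolmogorov--Riesz criterion applies.
\end{proof}

\begin{lemma}[cost of bending]\label{lem:bending}
Let $K\to P_d$ along a sequence, with $\eps=\norm W_2>0$ and $\E_0(W/\eps-w)^2\to0$ for some $w\in\cH$. Then for every $n$,
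\[
\liminf\ 3\E_0(qW)/\eps^2\geq\cG(w_n).
\]
\end{lemma}
\begin{proof}
The union of the sets $\relint F_v$ is a smooth hypersurface $\mathcal M$, on which $\E_0$ has a smooth positive density. Let $\chi$ be a smooth, compactly supported, $SO(3)$-invariant function on $\mathcal M$ with values in $[0,1]$. It is a cutoff on each face. Put
\[
\xi=\tfrac12g_{w_n},\qquad U(z)=(\xi v^T+v\xi^T,\,0)\quad(z\in F_v).
\]
The field $U$ is smooth, tangent to $\mathcal M$, and linear on each face. So $z\mapsto G_K(z+\eps U(z))$ is convex on each face, and Lemma \ref{lem:first} gives $\E_0\bigl(q_\chi G_K(z+\eps U)\bigr)\geq0$.

Near the support of $\chi$, write $z+\eps U=z_\eps+\lambda_\eps e$, where $\lambda_\eps$ is the least eigenvalue of $Y+\eps(\xi v^T+v\xi^T)$. For small $\eps$ we have $z_\eps\in\mathcal M$ and
\[
\lambda_\eps=-\eps^2\xi^TY^{-1}\xi+O(\eps^3).
\]
Since $G_K(z+\eps U)=W(z_\eps)-\lambda_\eps$, it follows that
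\begin{equation}\label{equ:moved}
\E_0\bigl(q_\chi W(z_\eps)\bigr)\geq-\eps^2\E_0(q_\chi\xi^TY^{-1}\xi)+O(\eps^3).
\end{equation}
The maps $z\mapsto z_\eps$ are a smooth family of embeddings with initial velocity $U$. Changing variables moves the dependence on $\eps$ from $W$ to the smooth weight:
\[
\E_0\bigl(q_\chi W(z_\eps)\bigr)=\E_0(q_\chi W)+\eps\E_0(\rho W)+O(\eps^2\norm W_2).
\]
Here $\rho$ is the smooth compactly supported function with $\E_0(\rho f)=\E_0(q_\chi\partial_Uf)$ for smooth $f$. By Lemma \ref{lem:first}, $\E_0(qW)\geq\E_0(q_\chi W)$. Together with \eqref{equ:moved} this gives
\begin{equation}\label{equ:dual}
\liminf\E_0(qW)/\eps^2\geq-\E_0(\rho w)-\E_0(q_\chi\xi^TY^{-1}\xi).
\end{equation}

Differentiating $Yv=0$ along $U$ shows that $v$ moves with velocity $-Y^{-1}\xi$. Extend $\Lambda(v)$ to $\RR^3$ by $\Lambda v=0$, so that $\tr(\Lambda(\xi v^T+v\xi^T))=0$. We see that $\partial_Uf=-\xi^TY^{-1}g_f$ for every smooth $f\in\cH$. The bilinear form $B(f,f')=\E_0(q_\chi g_f^TY^{-1}g_{f'})$ is $SO(3)$-invariant, so different degrees are orthogonal for it. Therefore
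\[
-\E_0(\rho w)=\lim_{n'\to\infty}\tfrac12B(w_n,w_{n'})=\tfrac12B(w_n,w_n).
\]
So the right side of \eqref{equ:dual} equals
\[
\tfrac14B(w_n,w_n)=\tfrac14\E_0\bigl(\chi\cL(g_{w_n}^TY^{-1}g_{w_n})\bigr).
\]
Let $\chi$ increase to 1.
\end{proof}

\begin{lemma}[second order condition]\label{lem:hessian}
There is $c_0>0$, depending only on $d$, such that $\cG(w)-\cP(w)\geq c_0\E_0w^2$ for every reduced $w\in\cH$ of finite degree.
\end{lemma}
\begin{proof}
Fix $v$ and write $\E=\E_{F_v}$. By \eqref{equ:wishart}, $\E Y=\frac52I$ and
\[
\E\tr(AY)\tr(BY)=\tfrac{25}4\tr A\tr B+\tfrac52\tr AB,\qquad
\E\tr(AYBY)=\tfrac{15}2\tr AB+\tfrac54\tr A\tr B .
\]
The density $\det Y\,e^{-\tr Y}$ vanishes on the boundary. So integration by parts gives, for polynomials $f$,
\begin{equation}\label{equ:parts}
\E(fY^{-1})=\E(fI-\nabla_Yf).
\end{equation}

\emph{The form $\cP$.} Let $\bar s=\sum_is_i$, $w_Y=\tr(\Lambda Y)$ and $w_x=s\cdot x$. Then
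\begin{gather*}
\E w_Y^2=30\alpha^2+\tfrac52|h|^2,\qquad\E w_x^2=\bar s^2+|s|^2,\qquad\E w_Yw_x=5\alpha\bar s,\\
\E\cL(w^2)=20\alpha^2+\tfrac{15}2|h|^2+4|s|^2 .
\end{gather*}
By Lemma \ref{lem:first}, $\E(qw^2)=\E\cL(w^2)+2\E w^2$. Next, $\partial_{(I,0)}q=\tr Y-6$, and $\E(f\tr Y)=(5+k)\E f$ if $f$ is homogeneous of degree $k$ in $Y$. Hence $\E(w^2\partial_{(I,0)}q)=\E w_Y^2-\E w_x^2$. Altogether, with $\langle\cdot,\cdot\rangle$ the inner product on $\mathbb S^2$,
\begin{equation}\label{equ:P}
\tfrac43\cP(w)=420\norm\alpha^2+120\langle\alpha,\bar s\rangle+14\norm{\bar s}^2+70\norm h^2+38\norm s^2 .
\end{equation}

\emph{The form $\cG$.} Let $g=g_w$ and $f=g^TY^{-1}g$. The second derivative of $f$ in a matrix direction $Z$ is $2y^TY^{-1}y$, where $y=(\tr\Lambda_aZ)_a-ZY^{-1}g$. By \eqref{equ:basis},
\[
\cL f=\sum_{a,b}(Y^{-1})_{ab}\tr(\Lambda_aY\Lambda_bY)-2\dv\Lambda\cdot g+\tfrac32g^TY^{-1}g+2\sum_ix_i^2\,\nabla s_i^TY^{-1}\nabla s_i,
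\]
where $\dv\Lambda=\nabla\alpha+\dv h$. For traceless symmetric $2\times2$ matrices $h_1,h_2$, a direct calculation gives $\sum_{a,b}(h_ah_b+h_bh_a)_{ab}=|h_1|^2+|h_2|^2$. Therefore
\[
\sum_{a,b}(\Lambda_a\Lambda_b+\Lambda_b\Lambda_a)_{ab}=2|\nabla\alpha|^2+4\nabla\alpha\cdot\dv h+|\nabla h|^2 .
\]
By \eqref{equ:parts}, the first term of $\cL f$ has mean
\[
\sum_a\E\tr(\Lambda_aY\Lambda_aY)-\tfrac52\sum_{a,b}(\Lambda_a\Lambda_b+\Lambda_b\Lambda_a)_{ab}
=15|\nabla\alpha|^2+5|\nabla h|^2-10\nabla\alpha\cdot\dv h .
\]
The last term has mean $4|\nabla s|^2$. For the two middle terms, \eqref{equ:parts} gives $\E g^TY^{-1}g=\E|g|^2-2\dv\Lambda\cdot\E g$, and we have
\[
\E g=5\nabla\alpha+\nabla\bar s,\qquad
\E|g|^2=30|\nabla\alpha|^2+\tfrac52|\nabla h|^2+10\nabla\alpha\cdot\nabla\bar s+|\nabla\bar s|^2+|\nabla s|^2 .
\]
Adding up and averaging over $v$,
\begin{equation}\label{equ:G}
\begin{aligned}
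\tfrac43\cG(w)={}&35\norm{\nabla\alpha}^2+10\langle\nabla\alpha,\nabla\bar s\rangle+\tfrac32\norm{\nabla\bar s}^2\\
&-\langle35\nabla\alpha+5\nabla\bar s,\dv h\rangle+\tfrac{35}4\norm{\nabla h}^2+\tfrac{11}2\norm{\nabla s}^2 .
\end{aligned}
\end{equation}

\emph{Comparison.} Let $\beta=\alpha+\bar s/7$. From \eqref{equ:P}, \eqref{equ:G} and the last identity in \eqref{equ:harmonics},
\begin{align*}
\tfrac43\bigl(\cG(w)-\cP(w)\bigr)={}&\tfrac{35}2\Bigl[\norm{\dv h-\nabla\beta}^2+\norm{\nabla\beta}^2-5\norm h^2-24\norm\beta^2\Bigr]\\
&+\tfrac12\bigl(11\norm{\nabla s}^2-76\norm s^2\bigr)+\tfrac1{14}\bigl(11\norm{\nabla\bar s}^2-76\norm{\bar s}^2\bigr).
\end{align*}
As $w$ is reduced, $s$ has only degrees $n\geq4$, where $n(n+1)\geq20$. So the second line is at least $72\norm s^2$. The bracket splits over the degrees $n\geq4$, and we apply \eqref{equ:harmonics} in each.
\begin{itemize}
\item If $n=4$, then $h=0$ and the bracket is $16\norm\beta^2$.
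\item If $n\geq5$ is odd, then $\beta=0$ and the bracket is at least $9\norm h^2$.
\item If $n\geq6$ is even, let $a=\norm{\dv h}$ and $b=\norm{\nabla\beta}$. Then $a^2\geq20\norm h^2$ and $b^2\geq42\norm\beta^2$. The bracket is at least $\frac34a^2-2ab+\frac{10}7b^2$. This form is positive definite, because $\frac34\cdot\frac{10}7=\frac{15}{14}>1$.
\end{itemize}
So the bracket is at least an absolute positive constant times $\norm h^2+\norm\beta^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polytopes}]
Take a closed Hausdorff ball around $P_d$ on which Theorem \ref{thm:local} holds, small enough to contain only convex bodies and no simplex. Let $K_M$ maximize the isotropic constant over the compact set of polytopes in the ball with at most $M$ vertices. As polytopes are dense, $L_{K_M}\to L_{P_d}$, and so $\dist(K_M,P_d)\to0$. For large $M$, an affine image of $K_M$ therefore lies in the interior of the ball. This image is the required local maximizer.
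\end{proof}

\end{document}
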